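\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Lp}{\mathrm L}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathsf M}
\newcommand{\B}{\mathcal B}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\dd}{\mathfrak d}
\newcommand{\nrm}[1]{\lVert #1\rVert_*}
\newcommand{\step}[1]{\bigskip\noindent\textbf{#1}}

\title{Initial traces and uniqueness for kinetic porous medium\\ and fast diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the nonnegative, locally bounded weak solutions of the kinetic equation $\partial_tf+v\cdot\nabla_xf=\Delta_vf^m$ for $0<|m-1|<1/d$, which is the whole nonlinear range in which a Dirac mass can be an initial datum. Every solution has a Radon measure as initial trace, and this measure determines the solution. No condition at infinity is imposed. In the fast diffusion case all Radon measures occur. In the porous medium case we find the necessary and sufficient growth condition, and the life span up to a constant factor. This extends to phase space the theorems of Aronson--Caffarelli, B\'enilan--Crandall--Pierre, Pierre, Dahlberg--Kenig and Herrero--Pierre. Uniqueness is proved by a blow-up at the initial time, together with a rigidity property: two global solutions for which Kato's inequality is an equality are ordered.

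\medskip\noindent
{\bf 2020 MSC\ } Primary: 35A02. Secondary: 35K65; 35Q84; 35R06; 35H10.

\noindent
{\bf Keywords\ } Nonlinear kinetic diffusion $\cdot$ Measure data $\cdot$ Initial trace $\cdot$ $\Lp^1$-contraction
\end{abstract}

\section{Introduction and main results}\label{Sec:Intro}

Let $d\ge1$ and $\Gamma\coloneqq\R^d\times\R^d\ni z=(x,v)$. We study nonnegative solutions of
\begin{equation}\label{eq:main}
\partial_tf+v\cdot\nabla_xf=\Delta_vf^m\quad\text{in }(0,T)\times\Gamma\,.
\end{equation}
This is Kolmogorov's equation if $m=1$. The diffusion in velocity is of porous medium type if $m>1$, and of fast diffusion type if $m<1$. In the range
\begin{equation}\label{eq:range}
0<|m-1|<\frac1d\,,
\end{equation}
Equation~\eqref{eq:main} has an explicit self-similar solution issued from a Dirac mass~\cite{BCD}. We ask which measures are initial data of solutions, and whether a measure determines the solution.

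By a \emph{solution} on an open time interval $I$, we mean a function $f\ge0$ which solves~\eqref{eq:main} in $\mathcal D'(I\times\Gamma)$, is locally bounded, and has a locally finite entropy production:
\[
f\in\Lp^\infty_\loc(I\times\Gamma)\,,\qquad\nabla_vf^{m/2}\in\Lp^2_\loc(I\times\Gamma)\,.
\]
Nothing is assumed at the endpoints of $I$ or as $|z|\to\infty$. Solutions belong to $\mathrm C\big(I;\Lp^1_\loc(\Gamma)\big)$, see Lemma~\ref{lem:chain}. All measures are nonnegative Radon measures. A measure $\mu$ on $\Gamma$ is the \emph{trace} of a solution $f$ on $(0,T)$ if $\int_\Gamma f(t)\,\varphi\,dz\to\int_\Gamma\varphi\,d\mu$ as $t\to0_+$, for every $\varphi\in\mathrm C_c(\Gamma)$.

\begin{theorem}[Initial trace and uniqueness]\label{thm1}
Assume~\eqref{eq:range} and let $T\in(0,\infty]$. Every solution on $(0,T)$ has a trace. Two solutions on $(0,T)$ with the same trace are equal.
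\end{theorem}

Theorem~\ref{thm1} requires no regularity of the trace, and no finiteness of its mass, moments or entropy. In order to describe the set of traces, we introduce for $\tau,r>0$
\[
Q_{\tau,r}(z_0)\coloneqq\Big\{z\in\Gamma\,:\,\frac{|x-x_0|^2}{\tau^2}+|v-v_0|^2\le r^2\Big\}\,,\qquad\M(\tau,r)\coloneqq r^\kappa\,\tau^{-\nu}\,,
\]
where
\[
\kappa\coloneqq2\,d+\frac2{m-1}\,,\qquad\nu\coloneqq\frac1{m-1}-d\,.
\]
We write $Q_{\tau,r}=Q_{\tau,r}(0)$ and $B_R=Q_{1,R}$. The number $\M(\tau,r)$ is, up to a constant, the mass that the equation spreads over $Q_{\tau,r}$ in time $\tau$. Under~\eqref{eq:range}, both $\kappa$ and $\nu$ have the sign of $m-1$. For $m>1$, we measure the growth of $\mu$ by
\[
\ell_\tau(\mu)\coloneqq\limsup_{r\to\infty}\frac{\mu(Q_{\tau,r})}{\M(\tau,r)}\,,
\]
a quantity which lies between $\tau^\nu\,\ell_1(\mu)$ and $\tau^{\nu+\kappa}\,\ell_1(\mu)$.

\begin{theorem}[Characterisation of the traces]\label{thm2}\hfill
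\begin{enumerate}
\item[\rm(i)] If $1-1/d<m<1$, every measure is the trace of a solution on $(0,\infty)$.
\item[\rm(ii)] If $1<m<1+1/d$, there are constants $0<c_*<C_*$, depending only on $d$ and $m$, such that the following holds for every $T\in(0,\infty)$. If $\ell_T(\mu)<c_*$, then $\mu$ is the trace of a solution on $(0,T)$. If $\mu$ is the trace of a solution on $(0,T)$, then $\ell_T(\mu)\le C_*$.
\item[\rm(iii)] If $m>0$ and $|m-1|\ge1/d$, there is no distributional solution $f\ge0$ of the Cauchy problem with $f,f^m\in\Lp^1_\loc\big([0,T)\times\Gamma\big)$ whose initial datum has an atom.
\end{enumerate}
\end{theorem}

In case (ii), $\mu$ is therefore a trace if and only if $\mu(B_R)=O(R^\kappa)$ as $R\to\infty$, and the solution is global if and only if $\mu(B_R)=o(R^\kappa)$. Finite measures generate global solutions, which depend continuously on the datum. Let $\B_M$ denote the self-similar solution of mass $M$, see~\eqref{eq:Barenblatt}.

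\begin{corollary}[Finite measures]\label{cor}
Assume~\eqref{eq:range}, and let $f^\mu$ be the solution with trace a finite measure~$\mu$, of mass $M>0$. For every $t>0$, $f^\mu(t)$ has mass $M$, and the map $\mu\mapsto f^\mu(t)$ is continuous from the narrow topology to $\Lp^1(\Gamma)$. Moreover,
\[
\int_\Gamma\big(f^\mu(t)-f^{\mu'}(t)\big)_+\,dz\le(\mu-\mu')_+(\Gamma)\quad\text{and}\quad\lim_{t\to\infty}\|f^\mu(t)-\B_M(t)\|_{\Lp^1(\Gamma)}=0\,.
\]
\end{corollary}

The main point is uniqueness. The $\Lp^1$-contraction does not give it, because two solutions $f$ and $g$ with the same singular trace could have disjoint, finely interlaced supports for small times. We use instead the \emph{defect} in the contraction, that is, the measure which records the cancellation between $(f-g)_+$ and $(f-g)_-$. This measure is locally finite up to $t=0$, so it disappears in a blow-up at a typical point of the trace. If $f\ne g$, the blow-up produces two global solutions which have no defect and are not ordered. We prove that such a pair does not exist. The scales of the blow-up have to be adapted to the trace, as the equation has a two-parameter group of dilations.

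Two questions are left open: whether locally unbounded distributional solutions exist, and which measures are traces when $|m-1|\ge1/d$.

\medskip The parabolic versions of these statements are classical. Nonnegative solutions of the heat equation were classified by Widder~\cite{Widder}, and a counterpart for linear Kolmogorov equations is due to Polidoro~\cite{Polidoro}. For $\partial_tu=\Delta u^m$ with $m>1$, the growth of traces was found by Aronson and Caffarelli~\cite{AC}, and existence under this condition by B\'enilan, Crandall and Pierre~\cite{BCP}. Uniqueness was proved by Pierre~\cite{Pierre} for finite measures and by Dahlberg and Kenig~\cite{DK1} in general. For fast diffusion, we refer to~\cite{HP,DK2}, and to~\cite{BF} for the nonexistence with Dirac data. The book~\cite{Vazquez} gives a full account of the case $m>1$. Pierre's proof uses the monotonicity in time of the Newtonian potential of $u$. This argument does not carry over to~\eqref{eq:main}, since $(-\Delta_v)^{-1}$ does not commute with free transport. For~\eqref{eq:main} itself, Brigati, Carlier and Dolbeault~\cite{BCD} found the solution $\B_M$ and showed that it governs the large time behaviour of a class of integrable solutions. With an additional friction term, solutions with finite free energy are built by a minimising-movement scheme in~\cite{BCDQ}. We are not aware of an earlier existence or uniqueness theorem for~\eqref{eq:main} with general measure data. Several of our tools are borrowed. The pointwise bounds combine the iteration methods for kinetic equations of~\cite{PP,GIMV} with intrinsic scaling~\cite{DiBenedetto}. The logarithmic test function of Section~\ref{Sec:Rigidity} goes back to Moser~\cite{Moser}. The idea of exploiting the equality case in the $\Lp^1$-contraction is familiar from large time asymptotics, see~\cite{OR} and~\cite{Vazquez}.

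\medskip Section~\ref{Sec:Local} collects the local estimates. The rigidity of pairs without defect is established in Section~\ref{Sec:Rigidity}. In Section~\ref{Sec:Uniqueness} we prove uniqueness, under a growth condition if $m>1$. In Section~\ref{Sec:Traces} we show that this condition always holds and complete the proofs.

\section{Local estimates and comparison}\label{Sec:Local}

Condition~\eqref{eq:range} is assumed everywhere except in the last step of Section~\ref{Sec:Traces}. In particular, $0<m<2$. We write $\T=\partial_t+v\cdot\nabla_x$, $\nabla=\nabla_v$, and
\[
k\coloneqq d\,(m-1)\in(-1,1)\,,\qquad\gamma\coloneqq\frac{1-k}{1+k}=\frac{2\,\nu}\kappa>0\,.
\]
We fix a smooth $\zeta:\Gamma\to[0,1]$, equal to $1$ on $B_1$ and supported in $B_2$, and set $\zeta_R=\zeta(\cdot/R)$. The functions $v\cdot\nabla_x\zeta_R$, $R\,\nabla\zeta_R$ and $R^2\Delta_v\zeta_R$ are bounded independently of $R$ and vanish outside $B_{2R}\setminus B_R$.

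\step{Step 1: Scaling and the self-similar solution.} The \emph{rescaling} of a solution $f$ at $(t_0,z_0)$ with parameters $(\tau,r)$ is
\begin{equation}\label{eq:scaling}
\tilde f(t,x,v)=\frac1A\,f\big(t_0+\tau\,t,\;x_0+\tau\,t\,v_0+\tau\,r\,x,\;v_0+r\,v\big)\,,\qquad A^{m-1}=\frac{r^2}\tau\,.
\end{equation}
It is again a solution. At $t=0$, the ball $B_R$ corresponds to $Q_{\tau,Rr}(z_0)$. Masses are divided by
\[
A\,\tau^d\,r^{2d}=A^{1+k}\,\tau^{2d}=\M(\tau,r)\,.
\]
With $y=x/\big((1+k)\,t\big)$ and a constant $a$ with the sign of $m-1$, let
\begin{equation}\label{eq:Barenblatt}
\B_M=\Big(\frac{m-1}m\,p\Big)_+^{\frac1{m-1}},\qquad p=a\,t^{\gamma-1}-\frac{|v|^2-(3+k)\,v\cdot y+(3+k)\,|y|^2}{(1+k)\,t}\,.
\end{equation}
This is the solution of~\cite{BCD}. Indeed, $\T p=(m-1)\,p\,\Delta_vp+|\nabla p|^2$ by direct computation, and the quadratic form is positive definite because $|k|<1$. We have
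\[
\B_M(t,x,v)=t^{-d\,(1+\gamma)}\,\B_M\big(1,\,t^{-1-\gamma/2}\,x,\,t^{-\gamma/2}\,v\big)\,.
\]
The function $\B_M(1)$ is continuous, bounded, integrable, and positive at the origin. We choose $a$ so that its mass is $M$. The trace of $\B_M$ is then $M\,\delta_0$.

\step{Step 2: Chain rule and compactness.}
\begin{lemma}\label{lem:chain}
Let $u=(u_1,\dots,u_n)$ be locally bounded in $I\times\Gamma$. Assume that $\T u_i=\nabla\cdot G_i$ with $\nabla u_i,G_i\in\Lp^2_\loc$. Then $u\in\mathrm C\big(I;\Lp^2_\loc(\Gamma)\big)$ and, for every $\Phi\in\mathrm C^2(\R^n)$,
\[
\T\Phi(u)=\nabla\cdot\sum_i\partial_i\Phi(u)\,G_i-\sum_{i,j}\partial^2_{ij}\Phi(u)\,G_i\cdot\nabla u_j\,.
\]
\end{lemma}
\begin{proof}
Let $\varrho_\epsilon$ be a radial mollifier on $\R\times\Gamma$ and $u^\epsilon=\varrho_\epsilon*u$. Since $\varrho_\epsilon$ is even in the velocity,
\[
\T u^\epsilon-\varrho_\epsilon*\T u=\int w\cdot\nabla_y\varrho_\epsilon(s,y,w)\,\big(u(t-s,x-y,v-w)-u(t-s,x-y,v)\big)\,ds\,dy\,dw\,.
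\]
This is $O(\epsilon)$ in $\Lp^2_\loc$, so the classical chain rule for $u^\epsilon$ passes to the limit. The localised energy identity for $u^\epsilon-u^{\epsilon'}$ shows that $(u^\epsilon)$ is Cauchy in $\Lp^2_\loc(\Gamma)$, locally uniformly in time.
\end{proof}

Lemma~\ref{lem:chain} applies to solutions, because $\nabla f=\frac2m\,f^{1-m/2}\,\nabla f^{m/2}$ and $\nabla f^m=2\,f^{m/2}\,\nabla f^{m/2}$. If $\Psi'(s)=m\,s^{m-1}\,\Phi'(s)$, it gives
\begin{equation}\label{eq:entropy}
\T\Phi(f)-\Delta_v\Psi(f)=-\frac4m\,f\,\Phi''(f)\,\big|\nabla f^{m/2}\big|^2\,.
\end{equation}
Take $\Phi(s)=(s+\epsilon)\log(s+\epsilon)$, test with $\zeta_R$ and let $\epsilon\to0_+$. We obtain
\begin{equation}\label{eq:energy}
f\le A\ \text{ in }(s,t)\times B_{2R}\quad\Longrightarrow\quad\int_s^t\!\!\int_{B_R}\big|\nabla f^{m/2}\big|^2\le C(A,R)\,(1+t-s)\,.
\end{equation}

We fix an exponent $q$ with $1<q<\frac{4d+2}{4d+1}$.
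\begin{lemma}\label{lem:hypo}
Let $K\subset\R\times\Gamma$ be compact. The set of all $u$ such that $\T u=\nabla\cdot G+H$, where $u,G,H\in\Lp^1$ are supported in $K$ and $\|\nabla u\|_{\Lp^1}+\|G\|_{\Lp^1}+\|H\|_{\Lp^1}\le1$, is relatively compact in $\Lp^q$.
\end{lemma}
\begin{proof}
We have $(\T-\Delta_v)\,u=\nabla\cdot(G-\nabla u)+H$. With Kolmogorov's Gaussian kernel $\mathcal K(t,z;t',z')$, see~\cite{Kolmogorov}, this gives
\[
u=\int_K\Big(\mathcal K(\cdot\,;t',z')\,H(t',z')-\nabla_{v'}\mathcal K(\cdot\,;t',z')\cdot(G-\nabla u)(t',z')\Big)\,dt'\,dz'\,.
\]
For $s=t-t'>0$, the $\Lp^q(dz)$ norms of $\mathcal K$ and $\nabla_{v'}\mathcal K$ are constant multiples of $s^{-2d(1-1/q)}$ and $s^{-1/2-2d(1-1/q)}$. By the choice of $q$, both kernels belong to $\Lp^q$ on bounded time intervals. They depend on $(t',z')$ through a Galilean translation, hence continuously in $\Lp^q(K)$. Thus $u$ lies in the closed convex hull of a fixed compact subset of $\Lp^q(K)$.
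\end{proof}

Applying Lemma~\ref{lem:hypo} after multiplication by a cut-off, and using~\eqref{eq:energy}, we obtain the following \emph{compactness property}: a sequence of solutions which is locally uniformly bounded has a subsequence that converges in $\Lp^1_\loc(I\times\Gamma)$ to a solution.

\step{Step 3: From mass bounds to pointwise bounds.} Let $\Cyl_\rho\coloneqq(-\rho,0)\times B_\rho$.
\begin{lemma}\label{lem:DG}
For $0<a<b<1$, there is $\eta_0>0$ with the following property. Let $f$ be a solution on $(-1,0)$ with $f\le1$ in $\Cyl_1$. If $|\{f>a\}\cap\Cyl_1|\le\eta_0$, then $f\le b$ in $\Cyl_{1/2}$. If $|\{f<b\}\cap\Cyl_1|\le\eta_0$, then $f\ge a$ in $\Cyl_{1/2}$.
\end{lemma}
\begin{proof}
Set $J_n=\big(b-2^{-n}(b-a),1\big]$ in the first case and $J_n=\big[0,a+2^{-n}(b-a)\big)$ in the second. Let $\rho_n=(1+2^{-n})/2$ and $Y_n=|\{f\in J_n\}\cap\Cyl_{\rho_n}|$.

Choose a smooth $\beta:[0,1]\to[0,1]$, equal to $1$ on $J_{n+1}$ and to $0$ outside $J_n$, with $\beta'^2+|\beta''|\le C\,4^n$. Let $\Phi$ and $\Psi$ be as in~\eqref{eq:entropy}, vanishing outside $J_n$, with $\Phi''=\beta'^2+|\beta''|$. Let $\varphi$ be a cut-off with values in $[0,1]$, equal to $1$ on $\Cyl_{\rho_{n+1}}$ and to $0$ for $t\le-\rho_n$ or $|z|\ge\rho_n$, with first and second derivatives bounded by $C\,4^n$. We test~\eqref{eq:entropy} with $\varphi$. The term at the final time has the good sign since $\Phi\ge0$, and $f\in[a,b]$ wherever $\Phi''(f)\ne0$. Hence
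\[
\int_{\Cyl_1}\varphi\,\big(\beta'^2+|\beta''|\big)(f)\,\big|\nabla f^{m/2}\big|^2\le C^{n+1}\,Y_n\,.
\]
The function $u=\varphi^2\,\beta(f)$ solves $\T u=\nabla\cdot G+H$, with $G=\varphi^2\,\beta'(f)\,\nabla f^m$ and
\[
H=\beta(f)\,\T\varphi^2-\beta'(f)\,\nabla\varphi^2\cdot\nabla f^m-\varphi^2\,\beta''(f)\,\nabla f\cdot\nabla f^m\,.
\]
By the Cauchy--Schwarz inequality, $\nabla u$, $G$ and $H$ are bounded by $C^{n+1}\,Y_n$ in $\Lp^1(\Cyl_1)$. Multiply $u$ by a nonincreasing cut-off $\chi(t)$ which vanishes near $t=0$. The new source term $\chi'\,u$ is nonpositive and has integral $-\int\chi\,H$, so it obeys the same bound. We apply Lemma~\ref{lem:hypo} and let $\chi\uparrow1$, which gives $Y_{n+1}\le(C^{n+1}\,Y_n)^q$. Since $q>1$, we have $Y_n\to0$ if $Y_0$ is small enough.
\end{proof}

\begin{lemma}\label{lem:eps}
There is $\eta=\eta(d,m)>0$ with the following property. If $f$ is a solution on an interval containing $[-1,0]$ and $\int_{B_1}f(t)\le\eta$ for all $t\in(-1,0)$, then $f\le1$ in $\Cyl_{1/2}$.
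\end{lemma}
\begin{proof}
Given $M_0>0$ and $A_j=2^{j+1}$, define $(\tau_j,r_j)$ by $r_j^2/\tau_j=A_j^{m-1}$ and $\M(\tau_j,r_j)=M_0$, that is,
\[
\tau_j^{2d}=M_0\,A_j^{-(1+k)}\,,\qquad r_j^{4d}=M_0\,A_j^{-(1-k)}\,.
\]
Both sequences decay geometrically because $|k|<1$. We fix $M_0$ such that $\sum_{j\ge0}(\tau_j+r_j)\le1/2$, and set $\rho_0=1/2$ and $\rho_{j+1}=\rho_j+\tau_j+r_j$. Let $\eta=M_0\,\eta_0/4$, where $\eta_0$ corresponds to $a=1/4$ and $b=1/2$.

Suppose that $f\le2^{j+1}$ in $\Cyl_{\rho_{j+1}}$, and rescale at any point of $\Cyl_{\rho_j}$ with parameters $(\tau_j,r_j)$. The image of $\Cyl_1$ is contained in $\Cyl_{\rho_{j+1}}$. Hence $\tilde f\le1$ in $\Cyl_1$ and $|\{\tilde f>1/4\}\cap\Cyl_1|\le4\,\eta/M_0=\eta_0$, so that $\tilde f\le1/2$ in $\Cyl_{1/2}$. The images of the interior of $\Cyl_{1/2}$ cover the interior of $\Cyl_{\rho_j}$. Therefore $f\le2^j$ in $\Cyl_{\rho_j}$. As $f$ is bounded in $\Cyl_1$, the claim follows by a downward induction on $j$.
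\end{proof}

If $f$ is a solution on $(0,T)$ with mass at most $M$ at all times, we may rescale at any $(t_0,z_0)$ with $\tau=t_0/2$ and $\M(\tau,r)=M/\eta$. This yields
\begin{equation}\label{eq:smoothing}
\|f(t)\|_{\Lp^\infty(\Gamma)}\le C\,\big(M\,t^{-2d}\big)^{\frac1{1+k}}\,.
\end{equation}

\step{Step 4: The defect measure.} Let $f$ and $g$ be two solutions, $w=f-g$ and $\psi=f^m-g^m$. On the set where $f\ge g$ and $f>0$, let $\theta=g/f\in[0,1]$. Then
\begin{equation}\label{eq:split}
\nabla\psi=m\,f^{m-1}\,\nabla w+E\,,\qquad|E|\le2\,f^{m/2-1}\,w\,\big|\nabla g^{m/2}\big|\,.
\end{equation}
Indeed, $E=2\,f^{m/2}\,(\theta^{1-m/2}-\theta^{m/2})\,\nabla g^{m/2}$, and both powers of $\theta$ lie in $[\theta,1]$.

\begin{lemma}[Kato's inequality]\label{lem:Kato}
There is a measure $\dd$ on $I\times\Gamma$, the \emph{defect} of $(f,g)$, such that
\begin{equation}\label{eq:Kato}
\T w_+-\Delta_v\psi_+=\T w_--\Delta_v\psi_-=-\,\dd\,.
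\end{equation}
\end{lemma}
\begin{proof}
The first equality is the equation for $w$. Let $\beta_\epsilon$ be smooth and convex, with $\beta_\epsilon=0$ on $\R^-$, $\beta_\epsilon'=1$ on $[\epsilon,\infty)$ and $\beta_\epsilon''\le2/\epsilon$. By~\eqref{eq:split} and Young's inequality, on $\{w>0\}$ we have
\[
\nabla w\cdot\nabla\psi\ge-\frac{w^2}{m\,f}\,\big|\nabla g^{m/2}\big|^2\ge-\frac wm\,\big|\nabla g^{m/2}\big|^2\,.
\]
Lemma~\ref{lem:chain} then gives
\[
\T\beta_\epsilon(w)-\nabla\cdot\big(\beta_\epsilon'(w)\,\nabla\psi\big)\le\frac2m\,\mathbf 1_{\{0<w<\epsilon\}}\,\big|\nabla g^{m/2}\big|^2\,.
\]
The right-hand side tends to $0$ in $\Lp^1_\loc$. Since $w$ and $\psi$ have the same sign, $\beta_\epsilon'(w)\,\nabla\psi\to\nabla\psi_+$. Hence the distribution $\T w_+-\Delta_v\psi_+$ is nonpositive.
\end{proof}

Let $h$ be a solution which is bounded in $\Lp^1\cap\Lp^\infty(\Gamma)$, and let $f$ be an arbitrary solution. We test~\eqref{eq:Kato} for the pair $(h,f)$ with $\zeta_R$, and use $(h-f)_+\le h$ and $(h^m-f^m)_+\le h^m$. The error terms vanish as $R\to\infty$. For $m<1$, this follows from $R^{-2}\int_{B_{2R}}h^m\le C\,R^{-2(1+k)}$. We obtain
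\begin{equation}\label{eq:contraction}
\int_\Gamma(h-f)_+(t)\le\int_\Gamma(h-f)_+(s)\qquad\text{for }s<t\,.
\end{equation}
The same cut-off argument shows that the mass of $h$ is constant.

\step{Step 5: Bounded and integrable data.} Let $h_0\in\mathrm C_c^\infty(\Gamma)$ be nonnegative. Fix a smooth $\mathbb Z^d$-periodic field $b$ with $b(v)=v$ near the origin, and let $\epsilon_n=n^{-2d-1}$. On the torus $(\R/n\mathbb Z)^{2d}$, with $n$ large, the problem
\[
\partial_th_n+n\,b(v/n)\cdot\nabla_xh_n=\Delta_vh_n^m+\epsilon_n\,\Delta_xh_n\,,\qquad h_n(0)=h_0+\epsilon_n\,,
\]
is uniformly parabolic in the range $[\epsilon_n,\|h_0\|_{\Lp^\infty}+\epsilon_n]$. It has a global smooth solution with values in that range~\cite{LSU}, and with constant mass. As in~\cite{BCDQ}, compactness in $x$ comes from translation invariance and contraction: each $\partial_{x_i}h_n$ solves a linear Fokker--Planck equation, so its $\Lp^1$ norm does not increase. Each $\partial_{v_i}h_n$ solves the same equation with a source bounded by $C\,|\nabla_xh_n|$. Thus $\|\nabla_{x,v}h_n(t)\|_{\Lp^1}\le C\,(1+t)$.

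The equation makes $t\mapsto\int h_n(t)\,\varphi$ equi-Lipschitz for every test function $\varphi$, so a subsequence converges in $\Lp^1_\loc(\Gamma)$, locally uniformly for $t\ge0$. The proof of~\eqref{eq:energy} applies to $h_n$, and the limit is a solution, which we denote by $S_th_0$. By~\eqref{eq:contraction} and~\eqref{eq:energy}, this definition extends to every nonnegative $h_0\in\Lp^1\cap\Lp^\infty(\Gamma)$. The function $t\mapsto S_th_0$ is a solution, belongs to $\mathrm C\big([0,\infty);\Lp^1(\Gamma)\big)$, is bounded by $\|h_0\|_{\Lp^\infty}$, and has the mass of $h_0$.

\section{Solutions without defect are ordered}\label{Sec:Rigidity}

In this section we prove the following rigidity property. It involves no growth condition.

\begin{proposition}\label{prop:rigid}
Let $f$ and $g$ be solutions on $(0,\infty)$ with zero defect. For every $t_0>0$, either $f(t_0)\le g(t_0)$ a.e., or $g(t_0)\le f(t_0)$ a.e.
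\end{proposition}

\noindent\textbf{Step 1: A strong comparison principle.} We first show that a strict inequality between two solutions spreads at least as fast as the support of a solution.

\begin{lemma}\label{lem:strong}
Let $f\ge g$ be solutions on $(0,\infty)$ and $t_0>0$. Let $h_0\in\Lp^1\cap\Lp^\infty(\Gamma)$ satisfy $0\le h_0\le f(t_0)$ and vanish a.e.~on $\{f(t_0)=g(t_0)\}$. Then $h(t)=S_{t-t_0}h_0$ vanishes a.e.~on $\{f(t)=g(t)\}$, for every $t>t_0$.
\end{lemma}
\begin{proof}
By~\eqref{eq:contraction}, $h\le f$. Fix $t_1>t_0$ and $\varphi=\zeta_R$. Let $K>0$ be a bound for $w=f-g\ge0$ on $[t_0,t_1]\times B_{2R}$, and set
\[
L=\log\Big(1+\frac K\epsilon\Big)\,,\qquad\beta(w)=\frac1L\,\log\Big(1+\frac w\epsilon\Big)\in[0,1]\,.
\]
On $\{f>0\}$, with $E$ as in~\eqref{eq:split}, define
\[
a=m\,f^{m-1}\,,\qquad\xi=\frac{h\,\nabla w}{\epsilon+w}\,,\qquad e=\frac{h\,E}{\epsilon+w}\,,\qquad\text{so that}\quad\frac{h\,\nabla\psi}{\epsilon+w}=a\,\xi+e\,.
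\]
On $\{f=0\}$, the functions $g$ and $h$ vanish, and so do all gradients, almost everywhere. We apply Lemma~\ref{lem:chain} to $\Phi(h,w)=h^2\,(1-\beta(w))$ and find
\[
\frac d{dt}\int_\Gamma\varphi^2\,h^2\,\big(1-\beta(w)\big)=\int_\Gamma\big(1-\beta(w)\big)\,I_1+\frac1L\int_{\{f>0\}}I_2\,,
\]
where
\begin{align*}
I_1&=h^2\,v\cdot\nabla_x\varphi^2-2\,\varphi^2\,\nabla h\cdot\nabla h^m-4\,\varphi\,h\,\nabla\varphi\cdot\nabla h^m\,,\\
I_2&=\varphi^2\,\big(2\,\xi\cdot\nabla h^m+(a\,\xi+e)\cdot(2\,\nabla h-\xi)\big)+2\,\varphi\,h\,(a\,\xi+e)\cdot\nabla\varphi\,.
\end{align*}
Young's inequality gives $I_1\le h^2\,|v\cdot\nabla_x\varphi^2|+2\,m\,h^{m+1}\,|\nabla\varphi|^2$. To estimate $I_2$, let
\[
H\coloneqq a^{-1/2}\,\big(|e|+|\nabla h^m|\big)+a^{1/2}\,\big(|\nabla h|+h\big)\,.
\]
Using $h\le f$, $m<2$ and~\eqref{eq:split}, we get
\[
H\le C\,\sqrt f\,\Big(\big|\nabla g^{m/2}\big|+\big|\nabla h^{m/2}\big|+f^{m/2}\Big)\,.
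\]
The right-hand side does not depend on $\epsilon$, and it belongs to $\Lp^2\big((t_0,t_1)\times B_{2R}\big)$ by~\eqref{eq:energy}. With $X=\varphi\,\sqrt a\,|\xi|$, we have $I_2\le-X^2+C\,X\,H+C\,H^2\le C'\,H^2$. The contribution of $I_2$ on $(t_0,t_1)$ is therefore at most $C/L$.

As $\epsilon\to0_+$, we have $L\to\infty$ and $1-\beta(w)\to\mathbf 1_{\{w=0\}}$. The term at time $t_0$ tends to $0$ by assumption, and we are left with
\[
\int_{\{w(t_1)=0\}}\zeta_R^2\,h(t_1)^2\le\int_{t_0}^{t_1}\!\!\int_\Gamma\Big(h^2\,|v\cdot\nabla_x\zeta_R^2|+2\,m\,h^{m+1}\,|\nabla\zeta_R|^2\Big)\,.
\]
Since $h$ is bounded in $\Lp^1\cap\Lp^\infty(\Gamma)$, the right-hand side vanishes as $R\to\infty$.
\end{proof}

\step{Step 2: Any two supports eventually meet.}
\begin{lemma}\label{lem:meet}
Let $h_1,h_2\in\Lp^1\cap\Lp^\infty(\Gamma)$ be nonnegative and nonzero. For $t$ large enough, the set $\{S_th_1>0\}\cap\{S_th_2>0\}$ has positive measure.
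\end{lemma}
\begin{proof}
Choose $c>0$ such that both sets $E_i=\{h_i>c\}$ have positive measure. Fix $A>0$ with $A\,\|\B_1(1)\|_{\Lp^\infty}\le c$. For $r>0$, let $\tau=r^2A^{1-m}$ and $M=\M(\tau,r)$. Then
\[
\B_M(\tau,x,v)=A\,\B_1\Big(1,\frac x{\tau\,r},\frac vr\Big)\le c\,,
\]
and $\B_M(\tau)/M$ is an approximation of the identity as $r\to0$. We can thus fix $r$ and two points $z_1$, $z_2$ such that $\int_{\Gamma\setminus E_i}\B_M(\tau,z-z_i)\,dz\le M/4$. The functions
\[
b_i(t,x,v)=\B_M(\tau+t,\;x-x_i-t\,v_i,\;v-v_i)
\]
are solutions, and $\int(b_i(0)-h_i)_+\le M/4$. By~\eqref{eq:contraction}, the integral of $b_i(t)$ over $\{S_th_i=0\}$ is at most $M/4$. If the two positivity sets are essentially disjoint at time $t$, it follows that $\int\min\{b_1(t),b_2(t)\}\le M/2$.

On the other hand, $\B_M(\tau+t)$ is self-similar, with width of order $t^{1+\gamma/2}$ in $x$ and $t^{\gamma/2}$ in $v$. The shifts $x_i+t\,v_i$ and $v_i$ are negligible on these scales because $\gamma>0$. Hence $\|b_1(t)-b_2(t)\|_{\Lp^1}\to0$, and $\int\min\{b_1(t),b_2(t)\}\to M$ as $t\to\infty$.
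\end{proof}

\step{Step 3: Proof of Proposition~\ref{prop:rigid}.} Let $u=\min\{f,g\}$. Since $u=f-w_+$, $u^m=f^m-\psi_+$ and the defect is zero, $u$ is a solution. Suppose that $f(t_0)$ and $g(t_0)$ are not ordered. For $R$ large, the functions
\[
h_1=f(t_0)\,\mathbf 1_{\{f(t_0)>g(t_0)\}\cap B_R}\,,\qquad h_2=g(t_0)\,\mathbf 1_{\{g(t_0)>f(t_0)\}\cap B_R}
\]
are nonzero. We apply Lemma~\ref{lem:strong} to the pairs $(f,u)$ and $(g,u)$. Up to null sets,
\[
\{S_{t-t_0}h_1>0\}\subset\{f(t)>g(t)\}\,,\qquad\{S_{t-t_0}h_2>0\}\subset\{g(t)>f(t)\}
\]
for all $t>t_0$. This contradicts Lemma~\ref{lem:meet}.\qed

\section{Uniqueness by blow-up at the initial time}\label{Sec:Uniqueness}

For $m>1$, let $\nrm\mu\coloneqq\sup_{R\ge1}R^{-\kappa}\mu(B_R)$. We call a solution on $(0,T)$ \emph{admissible} if
\[
\sup_{0<t<T'}\nrm{f(t)}<\infty\quad\text{for every }T'<T\,.
\]
This property is preserved by~\eqref{eq:scaling} with $t_0=0$. For $m<1$, we call every solution admissible. Here we prove Theorem~\ref{thm1} for admissible solutions.

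\step{Step 1: Estimates up to the initial time.}
\begin{lemma}\label{lem:initial}
Let $f$ and $g$ be admissible solutions on $(0,T)$.
\begin{enumerate}
\item[\rm(a)] The mass of $f(t)$ in any ball stays bounded as $t\to0_+$, $f^m\in\Lp^1_\loc\big([0,T)\times\Gamma\big)$, and $f$ has a trace $\mu$.
\item[\rm(b)] If $f(t)-g(t)\to0$ in $\Lp^1_\loc(\Gamma)$ as $t\to0_+$, then $f=g$.
\item[\rm(c)] Let $m>1$. There are $\delta\in(0,1)$ and $C>0$, depending only on $d$ and $m$, such that $T>1$ and $\nrm\mu\le\delta$ imply
\[
\nrm{f(t)}\le C\quad\text{and}\quad\|f(t)\|^{m-1}_{\Lp^\infty(B_R)}\le2\,R^2\,t^{\gamma-1}\qquad\text{for }0<t<1\,,\ R\ge1\,.
\]
\item[\rm(d)] Let $m<1$. For all $\tau,R>0$, there is $R'$ such that, if $T>\tau$, then $\sup_{0<t<\tau}\int_{B_R}f(t)$ is bounded in terms of $\tau$, $R$ and $\mu(B_{R'})$. For $s\in(0,\tau)$, the supremum of $f$ on $(s,\tau)\times B_R$ is bounded in terms of $s$ and of the same quantities.
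\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the existence of the trace follows from the first two assertions and the equation.

\smallskip\noindent\emph{The case $m<1$.} We adapt the estimate of~\cite{HP} by using the test function
\[
\varphi(t,x,v)=\zeta\Big(\frac{x-t\,v}{\tau\,r},\frac vr\Big)^{\frac2{1-m}}\,.
\]
It satisfies $\T\varphi=0$, and $|\Delta_v\varphi|\le C\,r^{-2}\varphi^m$ for $0\le t\le\tau$. By H\"older's inequality, $y(t)=\int f(t)\,\varphi(t)$ obeys
\[
|y'|\le C\,r^{-2}\,(\tau^dr^{2d})^{1-m}\,y^m=C\,\tau^{-1}\,\M(\tau,r)^{1-m}\,y^m\,.
\]
Therefore
\begin{equation}\label{eq:HP}
y(t)\le C\,\big(y(s)+\M(\tau,r)\big)\qquad\text{for }0<s,\,t<\min\{\tau,T\}\,.
\end{equation}
Taking $r$ large gives the mass bounds in (a) and (d). The integrability of $f^m$ follows from H\"older's inequality. For the pointwise bound in (d), we apply Lemma~\ref{lem:eps} to rescalings with a fixed time parameter smaller than $s$ and a small radius. This is possible because $\M\to\infty$ as the radius tends to $0$.

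Since $|f^m-g^m|\le|f-g|^m$, Lemma~\ref{lem:Kato} shows that~\eqref{eq:HP} also holds for $y=\int|f-g|\,\varphi$ when $s<t$. Letting $s\to0_+$ and then $r\to\infty$ proves (b), as $\kappa<0$.

\smallskip\noindent\emph{The case $m>1$.} Here $\gamma<1$. Suppose that $\nrm{f(t)}\le K$ on $(0,T')$, and let $\lambda^\kappa=3^\kappa K/\eta$. We rescale at $(t_0,z_0)\in(0,T')\times B_R$, $R\ge1$, with
\[
\tau=\min\big\{t_0/2,\;1/2,\;\lambda^{-2/\gamma}\big\}\,,\qquad r=\lambda\,R\,\tau^{\gamma/2}\le R\,.
\]
The image of $\Cyl_1$ is contained in $(0,T')\times B_{3R}$, and $\eta\,\M(\tau,r)=K\,(3R)^\kappa$. By Lemma~\ref{lem:eps}, $f^{m-1}\le r^2/\tau$ on the image of $\Cyl_{1/2}$. Hence
\begin{equation}\label{eq:sup}
\|f(t)\|^{m-1}_{\Lp^\infty(B_R)}\le C(K,T')\,R^2\,t^{\gamma-1}\qquad\text{for }0<t<T'\,,\ R\ge1\,.
\end{equation}
If $K=\delta_1\coloneqq3^{-\kappa}\eta$ and $T'\le1$, the constant can be taken equal to $2$. Estimate~\eqref{eq:sup} proves (a). Testing the equation with $\zeta_R$ now yields
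\begin{equation}\label{eq:Gronwall}
\nrm{f(t)}\le2^\kappa\,\nrm{f(s)}+C(K,T')\int_s^t\theta^{\gamma-1}\,\nrm{f(\theta)}\,d\theta\,,\qquad0\le s<t\le T'\,,
\end{equation}
where $f(0)=\mu$. By Lemma~\ref{lem:Kato} and $|f^m-g^m|\le m\max\{f,g\}^{m-1}|f-g|$, the same inequality holds for $|f-g|$. Gronwall's lemma gives (b).

To prove (c), let $t_1\in[0,1]$ be maximal such that $\nrm{f(t)}\le\delta_1$ on $(0,t_1)$. By~\eqref{eq:Gronwall} with $K=\delta_1$, we have $\nrm{f(t_1)}\le C_1\nrm\mu$ for some $C_1=C_1(d,m)\ge1$. Take $\delta<1$ with $2^{\kappa+1}C_1\,\delta\le\delta_1$. We use~\eqref{eq:Gronwall} again, with $s=t_1$ and the finite constant $K$ given by admissibility. It shows that $\limsup_{t\downarrow t_1}\nrm{f(t)}\le\delta_1/2$. Thus $t_1=1$, and (c) follows from~\eqref{eq:sup}.
\end{proof}

\step{Step 2: Choice of the scales.} We look for scales at which the trace is neither negligible nor too large, and at which the rescaled solutions remain bounded on arbitrarily long time intervals.

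\begin{lemma}\label{lem:scales}
Let $\mu$ be the trace of an admissible solution. Let $\sigma\le\mu$ be a measure, and let $K\subset\Gamma$ be a compact set with $\sigma(K)>0$. There are $c>0$, a sequence $\tau_n\to0$, Borel sets $E_n\subset K$ with $\sigma(E_n)\ge\sigma(K)/2$, and functions $r_n:E_n\to(0,1]$ which tend to $0$ uniformly, with the following property. Take any $z_n\in E_n$ and any admissible solution $f$ with trace $\mu$. Let $f_n$ be the rescaling of $f$ at $(0,z_n)$ with parameters $\big(\tau_n,r_n(z_n)\big)$, and let $\mu_n$ be its trace. Then
\begin{enumerate}
\item[\rm(a)] $\mu_n(B_1)\ge c$, and $\limsup_n\mu_n(B_R)<\infty$ for every $R$;
\item[\rm(b)] on every compact subset of $(0,\infty)\times\Gamma$, the functions $f_n$ are uniformly bounded for $n$ large;
\item[\rm(c)] $\displaystyle\lim_{t\to0_+}\limsup_n\int_0^t\!\!\int_{B_2}(f_n+f_n^m)=0$.
\end{enumerate}
\end{lemma}
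\begin{proof}
Let $K'=K+B_1$. For $\tau,r\le1$, the set $K$ is covered by $C\,(\tau r^2)^{-d}$ translates of $Q_{\tau,r/2}$. A translate which contains $z$ is included in $Q_{\tau,r}(z)$. Hence
\begin{equation}\label{eq:light}
\mu\big\{z\in K\,:\,\mu(Q_{\tau,r}(z))\le\M(\tau,r)\big\}\le C\,(\tau r^2)^{-d}\,\M(\tau,r)=C\,\big(r^2/\tau\big)^{\frac1{m-1}}\,.
\end{equation}

\smallskip\noindent\emph{The case $m>1$.} With $\delta$ as in Lemma~\ref{lem:initial} and $\sup\emptyset=0$, define
\[
\rho_\tau(z)\coloneqq\sup\big\{r>0\,:\,\mu(Q_{\tau,r}(z))\ge\delta\,\M(\tau,r)\big\}\,.
\]
Since $\nrm\mu<\infty$, we have $\rho_\tau\le C\,\tau^{\gamma/2}$ on $K$ for small $\tau$. The function $\rho_\tau$ is upper semicontinuous on $K$. It is nondecreasing in $\tau$, because $Q_{\tau,r}$ increases and $\M(\tau,r)$ decreases with $\tau$. By the monotonicity of $r\mapsto\mu(Q_{\tau,r}(z))$,
\begin{equation}\label{eq:stop}
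\mu(Q_{\tau,r}(z))\le\delta\,\M(\tau,r)\quad\text{for all }r\ge\rho_\tau(z)\,,\ r>0\,,\qquad\text{with equality if }r=\rho_\tau(z)\,.
\end{equation}
By~\eqref{eq:light} with $r=\tau$, the $\mu$-measure of $\{z\in K:\rho_\tau(z)<\tau\}$ tends to $0$ with $\tau$.

Let $u_n=\log_2\max\{\rho_{2^{-n}},2^{-n}\}$. For $n\ge n_0$, this sequence is nonincreasing and $-n\le u_n\le0$ on $K$. Set
\[
D_n\coloneqq\sum_{j=1}^{n-n_0}2^{-j}\,(u_{n-j}-u_n)\ge0\,.
\]
For fixed $j$, the sum of $u_{n-j}-u_n$ over $n_0+j\le n\le N$ is at most $j\,N$. Hence $\sum_{n_0<n\le N}D_n\le2\,N$ on $K$, and $\int_KD_n\,d\sigma\le3\,\sigma(K)$ for infinitely many $n$. We keep only these values of $n$, and define
\[
\tau_n=2^{-n}\,,\qquad r_n=\rho_{\tau_n}\,,\qquad E_n=\{z\in K\,:\,D_n(z)\le12\,,\ r_n(z)\ge\tau_n\}\,.
\]
By Markov's inequality, $\sigma(E_n)\ge\sigma(K)/2$ for $n$ large. On $E_n$ we have
\[
\rho_{2^j\tau_n}\le\Lambda_j\,r_n\qquad\text{for }1\le j\le n-n_0\,,\quad\text{where }\log_2\Lambda_j=12\cdot2^j\,.
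\]
By~\eqref{eq:stop}, $\mu_n(B_1)=\nrm{\mu_n}=\delta$. This proves (a), and (c) follows from Lemma~\ref{lem:initial}~(c). By~\eqref{eq:stop} again, the rescaling of $f$ at $(0,z_n)$ with parameters $(2^j\tau_n,\Lambda_jr_n)$ has a trace of norm at most $\delta$. This is the rescaling of $f_n$ at the origin with the fixed parameters $(2^j,\Lambda_j)$. Lemma~\ref{lem:initial}~(c) then bounds $f_n$ on compact subsets of $(0,2^j)\times\Gamma$. As $j$ is arbitrary, (b) holds.

\smallskip\noindent\emph{The case $m<1$.} Now $\M(\tau,r)$ decreases from $+\infty$ to $0$ as $r$ increases. Let $\tau=\tau_n=16^{-n}$. We write $Q_r(z)=Q_{\tau,r}(z)$ and $\M(r)=\M(\tau,r)$, and we measure distances in the norm whose balls are the sets $Q_r(z)$. Let $r_n(z)$ be the smallest $r\in2^{\mathbb Z}$ such that $\mu(Q_r(z))\ge\M(r)$. By~\eqref{eq:light} with $r=2^{-n}$, we have $\mu\{z\in K:r_n(z)>2^{-n}\}\to0$. For $1\le R\le2^n$ and $\Lambda>0$, we claim that
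\begin{equation}\label{eq:doubling}
F\coloneqq\big\{z\in K\,:\,r_n(z)\le2^{-n}\,,\ \mu\big(Q_{Rr_n(z)}(z)\big)>\Lambda\,\M\big(r_n(z)\big)\big\}\quad\text{satisfies}\quad\mu(F)\le\frac{C\,R^{2d}}\Lambda\,\mu(K')\,.
\end{equation}
On $F$ we have $\M(r_n)\le\mu(K')$, so $r_n$ takes finitely many values there. For each value $r$, choose a maximal family of points of $F\cap\{r_n=r\}$ with mutual distances larger than $r/2$. Denote all these points by $y_i$, and let $s_i=r_n(y_i)$. The sets $Q_{s_i/2}(y_i)$ cover $F$. By the minimality of $s_i$,
\[
\mu(F)\le\sum_i\M(s_i/2)\le C\sum_i\M(s_i)\,.
\]
Go through the balls $Q_{Rs_i}(y_i)$ in order of increasing radius, and keep a ball if it is disjoint from those already kept. Every ball $Q_{Rs_i}(y_i)$ then meets a kept ball $Q_{Rs_l}(y_l)$ with $s_l\le s_i$. For given $l$ and a given dyadic $r\ge s_l$, this happens for at most $C\,R^{2d}$ indices $i$ with $s_i=r$. The sum of $\M(r)$ over dyadic $r\ge s_l$ is at most $C\,\M(s_l)$. Hence
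\[
\sum_i\M(s_i)\le C\,R^{2d}\sum_{l\text{ kept}}\M(s_l)\le\frac{C\,R^{2d}}\Lambda\sum_{l\text{ kept}}\mu\big(Q_{Rs_l}(y_l)\big)\le\frac{C\,R^{2d}}\Lambda\,\mu(K')\,,
\]
which proves~\eqref{eq:doubling}.

Let $E_n$ be obtained by removing from $\{z\in K:r_n(z)\le2^{-n}\}$ the sets $F$ with $R=2^j$ and $\Lambda=\Lambda_0\,2^{(2d+1)j}$, for $0\le j\le n$. If $\Lambda_0$ is a large constant, then $\sigma(E_n)\ge\sigma(K)/2$ for $n$ large. For $z_n\in E_n$, we have $\mu_n(B_1)\ge1$ and $\mu_n(B_{2^j})\le\Lambda_0\,2^{(2d+1)j}$ for $j\le n$. This proves (a). Assertions (b) and (c) follow from Lemma~\ref{lem:initial}~(d) and H\"older's inequality.
\end{proof}

\step{Step 3: The common trace of $(f-g)_+$ and $(f-g)_-$.} Let $f$ and $g$ be admissible solutions with the same trace $\mu$, and let $\dd$ be their defect. For $0<s<t<T$ and $\varphi\in\mathrm C_c^\infty(\Gamma)$, Equation~\eqref{eq:Kato} reads
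\begin{equation}\label{eq:balance}
\int_\Gamma w_\pm(t)\,\varphi+\int_{(s,t)\times\Gamma}\varphi\,d\dd=\int_\Gamma w_\pm(s)\,\varphi+\int_s^t\!\!\int_\Gamma\big(w_\pm\,v\cdot\nabla_x\varphi+\psi_\pm\,\Delta_v\varphi\big)\,.
\end{equation}
By Lemma~\ref{lem:initial}~(a), the right-hand side is bounded as $s\to0_+$. Hence $\dd\big((0,t)\times B_R\big)<\infty$ for every $R$. It then follows from~\eqref{eq:balance} that $w_+(s)$ and $w_-(s)$ converge vaguely as $s\to0_+$. The two limits are equal, because $w_+-w_-=f-g$ tends vaguely to $0$. We call this limit $\sigma$. Since $w_+\le f$, we have $\sigma\le\mu$. If $\sigma=0$, then $f=g$ by Lemma~\ref{lem:initial}~(b).

\step{Step 4: Blow-up and conclusion.} Assume by contradiction that $\sigma(K)>0$ for some compact set $K$. Let $K'=K+B_1$, and take $\tau_n$, $E_n$ and $r_n$ from Lemma~\ref{lem:scales}.

For fixed $\tau\le1$, the sets $Q_{\tau,r}(z)$ are Euclidean balls in the variables $(x/\tau,v)$. Besicovitch's covering theorem~\cite[Theorem~2.7]{Mattila} therefore holds for them with a constant $N_d$ independent of $\tau$. For any measures $\lambda$, $\lambda'$ and any $\Lambda>0$, it gives
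\begin{equation}\label{eq:maximal}
\lambda'\big\{z\in K\,:\,\lambda(Q_{\tau,r}(z))>\Lambda\,\lambda'(Q_{\tau,r}(z))\text{ for some }r\le1\big\}\le\frac{N_d}\Lambda\,\lambda(K')\,.
\end{equation}
Let $\lambda_n$ be the image, under $(t,x,v)\mapsto(x-t\,v,v)$, of the restriction of $\dd$ to
\[
\big\{(t,x,v)\,:\,0<t<\sqrt{\tau_n}\,,\ (x-t\,v,v)\in K'\big\}\,.
\]
By Step~3, $\lambda_n(K')\to0$. We choose $\epsilon_n>0$ such that $\epsilon_n\to0$ and $\lambda_n(K')/\epsilon_n\to0$.

We apply~\eqref{eq:maximal} twice: to $(\lambda,\lambda')=(\mu,\sigma)$ with $\Lambda=4\,N_d\,\mu(K')/\sigma(K)$, and to $(\lambda,\lambda')=(\lambda_n,\mu)$ with $\epsilon_n$ in place of $\Lambda$. The two exceptional sets have $\sigma$-measure at most $\sigma(K)/4$ and $o(1)$. For $n$ large, there is thus a point $z_n\in E_n$ such that, for all $r\le1$,
\begin{equation}\label{eq:good}
\sigma\big(Q_{\tau_n,r}(z_n)\big)\ge\frac1\Lambda\,\mu\big(Q_{\tau_n,r}(z_n)\big)\,,\qquad\lambda_n\big(Q_{\tau_n,r}(z_n)\big)\le\epsilon_n\,\mu\big(Q_{\tau_n,r}(z_n)\big)\,.
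\end{equation}
We rescale at $(0,z_n)$ with parameters $\big(\tau_n,r_n(z_n)\big)$, and denote the rescaled objects by $f_n$, $g_n$, $\mu_n$, $\sigma_n$ and $\dd_n$. The three measures are divided by the same factor $\M$, and the change of variables in~\eqref{eq:scaling} commutes with free transport. By~\eqref{eq:good}, for every $R$ and for $n$ large,
\begin{equation}\label{eq:rescaled}
\sigma_n(B_1)\ge\frac c\Lambda\,,\qquad\dd_n\big\{0<t<\tau_n^{-1/2}\,,\ (x-t\,v,v)\in B_R\big\}\le\epsilon_n\,\mu_n(B_R)\longrightarrow0\,.
\end{equation}

By Lemma~\ref{lem:scales}~(b) and the compactness property, a subsequence of $(f_n,g_n)$ converges in $\Lp^1_\loc\big((0,\infty)\times\Gamma\big)$ to a pair $(f_\infty,g_\infty)$ of solutions on $(0,\infty)$. We may assume that it also converges in $\Lp^1_\loc(\Gamma)$ for a.e.~$t$. Passing to the limit in~\eqref{eq:Kato} with the help of~\eqref{eq:rescaled}, we find that $(f_\infty,g_\infty)$ has zero defect. On the other hand,~\eqref{eq:balance} with $\varphi=\zeta$ and $s\to0_+$ gives
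\[
\int_\Gamma(f_n-g_n)_\pm(t)\,\zeta\ge\sigma_n(B_1)-\dd_n\big((0,t)\times B_2\big)-C\int_0^t\!\!\int_{B_2}\big(f_n+g_n+f_n^m+g_n^m\big)\,.
\]
By~\eqref{eq:rescaled} and Lemma~\ref{lem:scales}~(c), both $(f_\infty-g_\infty)_+(t)$ and $(f_\infty-g_\infty)_-(t)$ are nonzero for a.e.~small $t>0$. This contradicts Proposition~\ref{prop:rigid}. Hence $\sigma=0$, and $f=g$.

\section{Existence and growth of the traces}\label{Sec:Traces}

\noindent\textbf{Step 1: Existence.} Let $\mu$ be a measure. Let $h_n\in\mathrm C_c^\infty(\Gamma)$ be obtained by mollifying $\mathbf 1_{B_n}\mu$ at scale $1/n$, and set $f_n(t)=S_th_n$. These solutions have finite mass, so they are admissible.

If $m<1$, the bounds of Lemma~\ref{lem:initial}~(d) hold for $f_n$ uniformly in $n$. A subsequence converges to a solution $f$ on $(0,\infty)$. For every test function $\varphi$ and $t<1$, the equation gives $|\int(f_n(t)-h_n)\,\varphi|\le C_\varphi\,t$. Hence $f$ has trace $\mu$. This proves Theorem~\ref{thm2}~(i).

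If $m>1$, let $c_*=2^{-\kappa}\delta$ and assume that $\ell_T(\mu)<c_*$. After a rescaling at the origin with parameters $(T,r)$, where $r$ is large, we may suppose that $T=1$ and $\nrm\mu\le c_*$. Then $\nrm{h_n}\le\delta$, and Lemma~\ref{lem:initial}~(c) applies to $f_n$. We conclude as before on $(0,1)$, with $t^\gamma$ in place of $t$. This proves the first assertion of Theorem~\ref{thm2}~(ii).

\step{Step 2: Every solution is admissible.} Let $m>1$. As in~\cite{AC}, the point is that a large concentrated mass forces a large value of the solution at a later time.

\begin{lemma}\label{lem:lower}
There is $c=c(d,m)\in(0,1)$ such that, for every bounded probability density $h_0$ supported in $B_c$, we have $S_th_0\ge c$ a.e.~in $(1-c,1)\times B_c$.
\end{lemma}
\begin{proof}
Otherwise, for each $n$ there is a solution $f_n(t)=S_th_n$ for which the statement fails with $c=1/n$. By~\eqref{eq:smoothing}, $\int f_n(t)^m\le C\,t^{\gamma-1}$, the sequence is locally bounded, and $f_n\le A$ for $t\ge1/2$ and some constant $A$. Every limit point is thus a solution with mass at most $1$ and trace $\delta_0$. It is admissible, so it equals $\B_1$ by Section~\ref{Sec:Uniqueness}.

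We rescale at $(1,0)$ with $r^2=\tau\,A^{m-1}$ and a small fixed $\tau$. Then $\tilde f_n\le1$ and $\tilde\B_1\ge2\,b$ in $\Cyl_1$, for some $b\in(0,1)$. Hence $|\{\tilde f_n<b\}\cap\Cyl_1|\to0$. By Lemma~\ref{lem:DG}, $\tilde f_n\ge b/2$ in $\Cyl_{1/2}$ for $n$ large, a contradiction.
\end{proof}

Let $f$ be any solution on $(0,T)$. Fix $t\in(0,T)$, and let $s\in(0,t)$ and $\tau=t-s$. Suppose that $\int_{Q_{\tau,cr}}f(s)\ge\M(\tau,r)$ for some $r>0$. We rescale at $(s,0)$ with parameters $(\tau,r)$. Then $\tilde f(0)$ is larger than a bounded probability density supported in $B_c$. By~\eqref{eq:contraction} and Lemma~\ref{lem:lower},
\[
f\ge c\,\big(r^2/t\big)^{\frac1{m-1}}\qquad\text{a.e.~in }(t-c\,\tau,t)\times Q_{\tau,cr}\,.
\]
Since $f$ is bounded near $(t,0)$, this is impossible when $r$ exceeds a threshold which does not depend on $s$. Hence there is $R_0=R_0(f,t)$ such that
\begin{equation}\label{eq:AC}
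\int_{Q_{t-s,R}}f(s)\le c^{-\kappa}\,\M(t-s,R)\qquad\text{for all }R\ge R_0\text{ and }s\in(0,t)\,.
\end{equation}
Given $T'<T$, we use~\eqref{eq:AC} with some $t\in(T',T)$ and conclude that $f$ is admissible. Together with Section~\ref{Sec:Uniqueness}, this proves Theorem~\ref{thm1}.

If $T$ is finite, we take $t=T/2$ and $s<T/4$ in~\eqref{eq:AC}. This gives $\int_{Q_{T/4,R}}f(s)\le c^{-\kappa}\,\M(T/4,R)$. Letting $s\to0_+$, we get $\ell_{T/4}(\mu)\le c^{-\kappa}$, and therefore $\ell_T(\mu)\le4^{\nu+\kappa}\,c^{-\kappa}\eqqcolon C_*$. The proof of Theorem~\ref{thm2}~(ii) is complete.

\step{Step 3: Proof of Corollary~\ref{cor}.} Let $\mu$ have mass $M$. By the construction of Step~1 and uniqueness, $f^\mu$ is global and has mass at most $M$. Hence~\eqref{eq:smoothing} holds. If $m>1$, it gives $\int f^\mu(t)^m\le C\,t^{\gamma-1}$. If $m<1$, we have $\int_{B_{2R}}f^\mu(t)^m\le C\,R^{-2k}$. Testing the equation with $\zeta_R$ and letting $R\to\infty$ shows that the mass is equal to $M$.

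Let $\mu_n\to\mu$ narrowly. The above bounds are uniform in $n$, so every limit point of $(f^{\mu_n})$ is a solution with trace $\mu$. By Theorem~\ref{thm1}, $f^{\mu_n}\to f^\mu$ in $\Lp^1_\loc\big((0,\infty)\times\Gamma\big)$. As the masses converge, every subsequence has a further subsequence which converges in $\Lp^1(\Gamma)$ for a.e.~$t$. By~\eqref{eq:contraction}, it converges for every $t>0$. This proves the continuity.

The contraction estimate follows by mollifying $\mu$ and $\mu'$ with the same kernel and passing to the limit in~\eqref{eq:contraction}. Finally, the rescaling of $f^\mu$ at the origin with parameters $(t,t^{\gamma/2})$ preserves the mass, and its trace tends narrowly to $M\,\delta_0$ as $t\to\infty$. The same rescaling leaves $\B_M$ invariant. Continuity at time $1$ gives $\|f^\mu(t)-\B_M(t)\|_{\Lp^1(\Gamma)}\to0$.

\step{Step 4: Optimality of the range of exponents.} It remains to prove Theorem~\ref{thm2}~(iii). Suppose that $f$ is such a solution, with initial datum $\mu$. By Galilean invariance, we may assume that $a\coloneqq\mu(\{0\})>0$.

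Let $m\ge1+1/d$. For $t\le\tau\le1$, the function $\varphi=\zeta\big((x-t\,v)/\tau,v\big)$ satisfies $\T\varphi=0$ and $|\Delta_v\varphi|\le C$. The support of $\varphi(t)$ is contained in $B_4$ and has volume at most $C\,\tau^d$. Since $\int_0^\tau\!\int_{B_4}f^m\to0$ as $\tau\to0_+$, we have $\int f(t)\,\varphi(t)\ge a/2$ for small $\tau$ and a.e.~$t<\tau$. H\"older's inequality then gives
\[
\int_0^\tau\!\!\int_{B_4}f^m\ge c\,a^m\,\tau^{1-d\,(m-1)}\ge c\,a^m\,,
\]
a contradiction.

Let $0<m\le1-1/d$, so that $\kappa\ge0$ and $\nu<0$. The proof of~\eqref{eq:HP} uses only the distributional formulation. For small $\tau$, $r\le1$ and a.e.~$t<\tau$, it gives
\[
a\le C\,\Big(\int_\Gamma f(t)\,\varphi(t)+\tau^{-\nu}\Big)\,,
\]
where $\varphi$ is the test function of~\eqref{eq:HP}. The integral tends to $0$ as $r\to0_+$, because $f(t)$ is locally integrable. Letting $\tau\to0_+$ gives $a=0$, again a contradiction.\qed

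\end{document}
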